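\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,hyperref,enumerate}

\title{Universal Factors for Tropical Polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{open}[theorem]{Open question}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\lin}{lin}
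\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\Newt}{Newt}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}
\begin{abstract}
We determine when a polytope $Q$ is a signed Minkowski sum of affine images of a polytope $P$. The answer depends on just two integers attached to each polytope. As a consequence, we characterize the tropical polynomials whose substitutions rationally factorize a power of every tropical polynomial, and the piecewise linear activation functions for which one layer represents every piecewise linear function exactly. The recent theorem that two hidden ReLU layers suffice is the case where $P$ is a pyramid over a cube. The proofs rest on the fact, established here, that virtual polytopes modulo those of lower dimension form an irreducible representation of the general linear group.

\smallskip
\noindent\textbf{Keywords.} Tropical polynomials, rational factorization, signed Minkowski sum, virtual polytopes, neural networks, Steinberg module\\
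\textbf{2020 MSC.} 14T15, 52B45, 52B20, 20G05, 68T07
\end{abstract}
\maketitle

In max-plus arithmetic, a tropical polynomial is a function $f(x)=\max_u(c_u+u\cdot x)$ with finitely many exponents $u\in\Z^n$. Tropical products and quotients are sums and differences of functions. The coefficients of $f$ induce a subdivision $\Delta_f$ of its Newton polytope $\Newt(f)$. Given a set $\cS$ of lattice polytopes, Lin and Tran \cite{LT} call $f$ an $\cS$-unit if $\Delta_f$ is trivial and $\Newt(f)$ is a translate of a member of $\cS$. They write $\Z[\cS]$ for the set of polynomials that are quotients of products of $\cS$-units. They describe $\Z[\cS]$ for certain finite sets $\cS$, ask for other families where membership can be decided, and propose such factorizations as a way to simplify deep neural networks.

Which shapes can serve as the factors? Simplices can, by triangulation. This is the tropical form of a theorem of Wang and Sun \cite{WS}. Bases for signed Minkowski decompositions are given in \cite{Fun,Cro}. For shapes that do not arise from a subdivision the question is much harder. It was conjectured that ReLU networks need logarithmic depth to compute a maximum \cite{HBDS}. After the counterexamples of \cite{BBHSY,RAB}, Brunck, Hertrich, Rue\ss, Stade and Yehudayoff \cite{BHRSY} proved that two hidden layers always suffice, by showing that pyramids over parallelepipeds can serve as the factors. See \cite{Zim,Myr} for related constructions. The proofs in \cite{BHRSY,Zim} use the combinatorics of this particular shape.

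This paper answers the question for every shape. Fix a subfield $\K\subseteq\R$. The tropical case is $\K=\Q$. Polytopes have vertices in $\K^n$, and matrices and coefficients of linear combinations are taken in $\K$. Let $h_P(x)=\max_{v\in P}v\cdot x$. The \emph{order} $\ord f$ of a linear combination $f$ of support functions is the least $k$ such that polytopes of dimension at most $k$ suffice to express it, with $\ord 0=-1$. For a polytope $P$, put
\[
\ord^\pm P=\max\{0,\ord(h_P\pm h_{-P})\},\qquad \ord P=\max\{\ord^+P,\ord^-P\}.
\]
Orders are detected by signed sums of edge lengths (cf.\ Section \ref{sec:algorithm}). For $n\ge2$, call $P\subset\R^n$ \emph{universal} if $\ord^+P$ and $\ord^-P$ are both at least $n-1$. Every $n$-dimensional pyramid is universal, whatever its base. So is every $n$-polytope with a simplex facet that is parallel to no other facet (cf.\ Proposition \ref{prop:pyramid}).

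\begin{theorem}[Minkowski factorization]\label{thm:minkowski}
Let $P,Q\subset\R^n$ be polytopes. There are invertible affine maps $A_i,B_j$ over $\K$ with
\[
Q+A_1P+\dots+A_rP=B_1P+\dots+B_sP
\]
if and only if $\ord^+Q\le\ord^+P$ and $\ord^-Q\le\ord^-P$. For $n\geq 2$, such maps exist for all $Q$ if and only if $P$ is universal.
\end{theorem}

Approximate versions are known in convex geometry. Schneider \cite{Sch} proved that signed sums of triangles are dense among convex bodies, and Alesker \cite{Ale} replaced the triangle by any non-symmetric body; see also \cite{SS}. Thus approximation sees only whether $P$ is centrally symmetric. Theorem \ref{thm:minkowski} concerns finite exact identities.

Our second result treats rational factorization. Part (ii) is a local factorization theorem in the sense of \cite{LT}. Up to taking a power, it solves their membership problem for all families closed under faces and integer linear maps.

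\begin{theorem}[Rational factorization]\label{thm:tropical}
Consider tropical polynomials in $n\ge2$ variables.
\begin{enumerate}[(i)]
\item Fix a polynomial $g$. Every polynomial has a tropical power that is a quotient of products of polynomials $g(Ax+b)$, with $A\in\Z^{n\times n}$ and $b\in\R^n$, if and only if $\Newt(g)$ is universal.
\item Let $\cS$ be a nonempty set of lattice polytopes closed under taking faces and applying nonsingular integer matrices. Some tropical power of $f$ lies in $\Z[\cS]$ if and only if each cell of $\Delta_f$ has order at most $\max_{P\in\cS}\ord P$.
\end{enumerate}
\end{theorem}

The third result is about neural networks. A \emph{PL function} is a difference of two maxima of finitely many affine functions with slopes in $\K^n$ and real constant terms. For $\K=\R$ these are all the continuous piecewise linear functions. Put
\[
f_x(y)=\lim_{\varepsilon\downarrow0}\frac{f(x+\varepsilon y)-f(x)}{\varepsilon},\qquad
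f_\infty(y)=\lim_{t\to\infty}\frac{f(ty)}{t},\qquad \ord f=\max_x\ord f_x .
\]
For a PL function $\sigma:\R^m\to\R$, let $\cN_n(\sigma)$ be the span of the functions $\sigma(Ax+b)$ with $A\in\K^{m\times n}$ and $b\in\R^m$. It consists of the functions computed by one hidden layer with activation $\sigma$.

\begin{theorem}[Exact representation by one layer]\label{thm:network}
Let $\sigma$ be a nonconstant PL function.
\begin{enumerate}[(i)]
\item $\cN_n(\sigma)$ contains every PL function on $\R^n$ if and only if the even and odd parts of $\sigma_\infty$ both have order at least $n-1$.
\item A PL function $f$ on $\R^n$ agrees on each bounded set with some member of $\cN_n(\sigma)$ if and only if $\ord f\le\ord\sigma$.
\end{enumerate}
\end{theorem}

The choice $\sigma(x)=\max(0,x_1+|x_2|+\dots+|x_n|)$ recovers the theorem of \cite{BHRSY}, which we do not use.

All three results come from one structure theorem. For $V=\K^n$, let $\cP(V)$ be the span of all support functions, that is, the space of virtual polytopes. Let $\cP_k(V)$ be the subspace of functions of order at most $k$, with $\cP_k(V)=0$ for $k<0$. Define
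\[
M(V)=\cP(V)/\cP_{n-1}(V),\qquad L_k=\{f\in\cP_k(V): f(-x)=(-1)^{k-1}f(x)\}.
\]

\begin{theorem}[Irreducibility]\label{thm:irreducible}
Let $n\ge1$.
\begin{enumerate}[(i)]
\item $M(V)$ is an irreducible representation of $\GL(V)$ over $\K$.
\item The $\GL(V)$-invariant subspaces of $\cP(V)$ are exactly the spaces $L_a\oplus L_b$ with $a$ odd, $b$ even and $-2\le a,b\le n$.
\end{enumerate}
\end{theorem}

No topology is involved here, and $M(V)$ has infinite dimension for $n\ge2$. The main outside input is the irreducibility of the Steinberg representation, due to Putman and Snowden \cite{PS}. We also borrow two ideas from their proof: the reduction to functionals invariant under unipotent matrices, and the use of linear recurrences along dilations.

In outline, a proper invariant subspace of $M(V)$ is killed by an eigenfunctional of the triangular matrices, whose value on a generic simplex is a rational function of the vertices. This function cannot be a nonzero polynomial, so the functional has singularities. The singularities can only detect faces in a fixed direction. By induction, a nonzero invariant subspace already realizes all possible data on such faces, so the subspace must be zero.

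\textbf{Organization}. Section \ref{sec:background} gives background and Section \ref{sec:faces} relates order to faces. Section \ref{sec:irreducible} proves Theorem \ref{thm:irreducible}(i), and Section \ref{sec:main} deduces the other results. Sections \ref{sec:families} and \ref{sec:algorithm} contain examples and algorithms, and Section \ref{sec:summary} lists open questions.

\textbf{Notations}. Throughout, $V$ is a $\K$-vector space of dimension $n\geq 1$ and $G=\GL(V)$. Polytopes lie in $V\otimes\R$, and support functions live on the real dual space, where we also take annihilators $W^\perp$. The subspace of $V$ parallel to a polytope $P$ is $\lin P$. A \emph{$W$-face} is a face $F$ with $\lin F=W$. The face of $P$ maximizing $\xi$ is $P^\xi$, so $(h_P)_\xi=h_{P^\xi}$. The map $v\mapsto b(v)u$ is written $u\otimes b$. The shift operator on sequences is $T$.

\section{Background}\label{sec:background}

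\subsection{Support functions}
A linear map $A$ acts on virtual polytopes by $Ah_P=h_{AP}$, that is, by $Af=f\circ A^{\top}$. Neither $f\mapsto Af$ nor $f\mapsto f_\xi$ increases order. For a subspace $W\subseteq V$ we regard $\cP(W)$ as a subspace of $\cP(V)$. Projecting onto $W$ shows that orders are the same in both.

We use the classical valuation property in the following form. If $\ell$ is concave and piecewise affine on a polytope containing all the $P_i$, then
\begin{equation}\label{eqn:valuation}
\sum_i c_i\one_{P_i}=0\quad\Longrightarrow\quad\sum_i c_i\max_{P_i}\ell=0 .
\end{equation}
Indeed, intersecting with $\{\ell\ge t\}$ and taking Euler characteristics gives $\sum_ic_i\one[t\le\max_{P_i}\ell]=0$ for all $t$, and one integrates over $t$.

\begin{lemma}\label{lem:units}
Every PL function has the form $f(x)=c+\sum_if_i(x-a_i)$ with $f_i\in\cP(V)$, and then $f_\infty=\sum_if_i$. If the constant terms of $f$ lie in $\K$, the $a_i$ can be chosen over $\K$.
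\end{lemma}
\begin{proof}
We may assume $f=\max_u(c_u+u\cdot x)$. Let $\hat c$ be the concave envelope of $u\mapsto c_u$. On a cell $C$ of $\Delta_f$ it has the form $c_C-u\cdot a_C$. The function $\one_{\Newt(f)}$ is an integer combination of the $\one_C$. By \eqref{eqn:valuation} with $\ell(u)=\hat c(u)+u\cdot x$, the value $f(x)$ is the same combination of the numbers $c_C+h_C(x-a_C)$.
\end{proof}

Suppose that a sequence $(y_m)_{m\ge0}$ is killed by $\prod_l(T-z_l)$, where the $z_l$ are commuting invertible operators. The constant term of this polynomial is invertible. So $y_0$ is an integer combination of images of $y_1,y_2,\dots$ under the group generated by the $z_l$.

\begin{lemma}\label{lem:limits}
\begin{enumerate}[(i)]
\item For a PL function $f$, the function $f_\infty$ is an integer combination of translates of the functions $mf(x/m)$, $m=1,2,\dots$.
\item A $G$-invariant subspace of $\cP(V)$ is invariant under all endomorphisms of $V$.
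\end{enumerate}
\end{lemma}
\begin{proof}
(i) In the notation of Lemma \ref{lem:units}, $y_m=mc+\sum_if_i(x-ma_i)$ equals $mf(x/m)$ for $m\ge1$ and $f_\infty$ for $m=0$. It is killed by $(T-1)^2\prod_i(T-z_i)$, where $z_i$ is translation by $a_i$.

(ii) Every matrix is a product of invertible matrices and copies of $\mathrm{diag}(0,1,\dots,1)$. Write $x=(t,x')$ and $y_m=f(mt,x')$ for $f\in\cP(V)$. It suffices to show that $y_0$ lies in the span of $Gf$. Lemma \ref{lem:units}, applied to $f(\pm1,\cdot)$, gives
\[
y_m=m|t|c^\pm+\sum_if_i^\pm(x'-m|t|a_i^\pm)\qquad\text{for }\pm t>0,\ m\ge0 .
\]
Let $z_i^\pm\in G$ be the substitution $x'\mapsto x'\mp ta_i^\pm$. These commute and preserve $t$. The operator $(T-1)^2\prod_{i,\pm}(T-z_i^\pm)$ kills $(y_m)$ on each of the sets $t>0$, $t<0$ and $t=0$.
\end{proof}

\subsection{Oriented simplices}
Write $[P]$ for the class of $h_P$ in $M=M(V)$. It is invariant under translations, and $[sP]=s[P]$ for $s>0$. A combination $\sum c_i\one_{P_i}$ that vanishes almost everywhere is a combination of indicators of polytopes of dimension less than $n$. So \eqref{eqn:valuation} gives $\sum c_i[P_i]=0$. From now on, identities between indicator functions are meant almost everywhere.

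For a tuple $v=(v_0,\dots,v_n)$ in $V$, let $\chi_v$ and $\langle v\rangle$ be the indicator function and the class of $\conv(v)$, each multiplied by $\sgn\det(v_1-v_0,\dots,v_n-v_0)$. Both are alternating in $v$, and vanish if $v$ is degenerate. For every $p\in V$,
\begin{equation}\label{eqn:cocycle}
\langle v_0,\dots,v_n\rangle=\sum_{i=0}^n\langle v_0,\dots,v_{i-1},p,v_{i+1},\dots,v_n\rangle ,
\end{equation}
because the same identity holds for $\chi$. The class of any one $n$-simplex generates $M$ as a representation of $G$.

\section{Faces and order}\label{sec:faces}

Let $0\ne W\subsetneq V$. Let $C(W^\perp)$ be the span of the indicators of polyhedral cones in $W^\perp$ defined over $\K$, modulo null sets and modulo indicators of cones that contain a line. For generic $\xi\in W^\perp$ we have $\lin P^\xi\subseteq W$. So $\xi\mapsto[P^\xi]$ is a step function on $W^\perp$ with values in $M(W)$, and it depends linearly on $h_P$. If $\dim P<n$, every normal cone of $P$ contains a line. We therefore obtain a linear map
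\[
\partial_W:M(V)\to M(W)\otimes C(W^\perp),\qquad [P]\mapsto\sum_{W\text{-faces }F}[F]\otimes[\text{normal cone of }F].
\]
For a hyperplane $H=\ker\xi$ the second factor has dimension one, and we write $\partial_H[P]=[P^\xi]-[P^{-\xi}]\in M(H)$. If $W\subsetneq H$, then
\begin{equation}\label{eqn:compatible}
\partial_W\alpha=0\quad\Longrightarrow\quad\partial_W\partial_H\alpha=0 .
\end{equation}
To see this, send a step function on $W^\perp$ to its germ at $\xi$ minus its germ at $-\xi$, viewed on $W^\perp/\R\xi$. A cone containing the line $\R\xi$ goes to zero. A cone containing another line goes to a combination of cones containing a line. So we get a map $\rho:C(W^\perp)\to C(W^\perp/\R\xi)$. Since $(P^{\pm\xi})^\eta=P^{\pm\xi+\varepsilon\eta}$ for small $\varepsilon>0$, we have $\partial_W\partial_H=(1\otimes\rho)\partial_W$.

Part (i) of the next lemma is known, see \cite{JT,KPS,BHRSY}. The operator in the proof appears in \cite{Zim}. We need the refinement (ii).

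\begin{lemma}\label{lem:reconstruct}
Let $n\ge2$ and $\alpha\in M(V)$.
\begin{enumerate}[(i)]
\item If $\alpha\ne0$ and $0<k<n$, then $\partial_W\alpha\ne0$ for some $W$ of dimension $k$.
\item If $\partial_W\alpha=0$, then $\alpha$ is a combination of classes of simplices with no $W$-face.
\end{enumerate}
\end{lemma}
\begin{proof}
Choose $e\in V$ and $\omega\in V^*$ with $\omega(e)=1$. For (ii), also require $e\notin W$ and $\omega|_W\ne0$. Let $\pi=1-e\otimes\omega$ and
\[
(\Theta f)(x)=f\bigl(x-\min(e\cdot x,0)\,\omega\bigr).
\]
If $\omega>0$ on a polytope $F$, then $\Theta h_F$ is the support function of the wedge $\conv(F\cup\pi F)$. Also $\Theta\cP_0\subseteq\cP_1$. Hence $\Theta\cP_j\subseteq\cP_{j+1}$, and $\Theta$ induces a map $M(H)\to M(V)$ for each hyperplane $H$. If $\omega>0$ on an $n$-polytope $P$, then $\one_P$ is the sum of the wedges below its upper facets minus the wedges below its lower facets. Thus
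\begin{equation}\label{eqn:reconstruct}
\alpha=\sum_{H\not\ni e}\Theta(\partial_H\alpha),
\end{equation}
where the normal of $H$ is taken positive on $e$. This proves (i) for $k=n-1$. The other cases follow from \eqref{eqn:compatible} by induction on $n$.

Suppose $\partial_W\alpha=0$. Then each $\partial_H\alpha$ is a combination of simplices with no $W$-face. This is trivial if $W\not\subseteq H$ or $W=H$, and follows from \eqref{eqn:compatible} and induction otherwise. Translate these simplices into $\{\omega>0\}$. A face of the wedge below such a simplex $F$ is a face of $F$, or lies in $\ker\omega$, or has $e$ among its directions. So by \eqref{eqn:reconstruct}, $\alpha$ is a combination of polytopes with no $W$-face.

Triangulate such a polytope barycentrically. Choose the points $p_F$ in the relative interiors of its faces in order of increasing dimension, so that $p_F\notin p_{F'}+W$ whenever $F'\subsetneq F$ and $\lin F\not\subseteq W$. If the simplex of a chain with largest member $F$ had direction $W$, then $W\subseteq\lin F\subseteq W$. This is excluded.
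\end{proof}

\begin{lemma}\label{lem:order}
Let $f\in\cP(V)$ have order $k\ge0$.
\begin{enumerate}[(i)]
\item For $1\le j\le k$ there are a subspace $W$ of dimension $j$ and $\xi\in W^\perp\cap V^*$ such that $f_\xi\in\cP(W)+\cP_0(V)$ has nonzero class in $M(W)$. If $j<n$ one can take $\xi\ne0$.
\item $f(-x)-(-1)^{k-1}f(x)$ lies in $\cP_{k-1}(V)$. Hence nonzero even functions have odd order, and nonzero odd functions have even order.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) Write $f=\sum_Wf^W+f'$, where the $W$ are distinct subspaces of dimension $k$, $f^W\in\cP(W)$ and $f'\in\cP_{k-1}(V)$. Some $f^W$ has nonzero class in $M(W)$. A generic $\xi\in W^\perp$ leaves $f^W$ unchanged. It replaces the polytopes in all other terms by faces parallel to proper subspaces of $W$. This settles $j=k$. Given $(W,\xi)$ with $\dim W\ge2$, Lemma \ref{lem:reconstruct}(i) provides $\eta\in V^*$, nonzero on $W$, such that $(f_\xi)_\eta=f_{\xi+\varepsilon\eta}$ has nonzero class in $M(W\cap\ker\eta)$. This lowers $j$ by one.

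(ii) The case $k=0$ is clear. Otherwise it suffices to show $[-P]=(-1)^{k-1}[P]$ in $M(W)$ when $\dim W=k$. This holds for $k=1$. For $k\geq 2$, induction gives
\[
\partial_H[-P]=[-(P^{-\xi})]-[-(P^{\xi})]=(-1)^{k-1}\partial_H[P]
\]
for all hyperplanes $H$ of $W$, and Lemma \ref{lem:reconstruct}(i) applies.
\end{proof}

The Steinberg representation $\St$ of $\GL_r(\K)$ is spanned by symbols $[u_1,\dots,u_r]$ of nonzero vectors in $\K^r$. The symbols are alternating, are unchanged by rescaling an entry, vanish on dependent tuples, and satisfy $\sum_i(-1)^i[u_0,\dots,\hat u_i,\dots,u_r]=0$. These relations give a presentation \cite{LS}. Putman and Snowden \cite{PS} proved that for any infinite field $\K$, the representation $\St$ is irreducible over every coefficient field.

With coefficients in $\K$, its endomorphisms are therefore scalars. Otherwise a proper extension field $\K'$ would act on $\St$, and the kernel of $\K'\otimes\St\to\St$ would contradict irreducibility over $\K'$.

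\begin{proposition}\label{prop:dense}
Let $0\neq W\subsetneq V$ and suppose that $M(W)$ is irreducible. If $N\subseteq M(V)$ is a nonzero invariant subspace, then $M(V)$ is spanned by $N$ and the classes of simplices with no $W$-face.
\end{proposition}
\begin{proof}
We first recall the link between cones and $\St$, cf.\ \cite{Dup}. Let $r=\dim W^\perp$. Send $[u_1,\dots,u_r]$ to $\sgn\det(u)$ times the class of the cone spanned by the $u_i$. Negating an entry is harmless, since the union of the old and new cones contains a line. For the last relation we may assume that $u_0,\dots,u_r$ span, so they have one linear dependence. If its coefficients take both signs, the relation compares two triangulations of their cone. Otherwise the nonzero terms triangulate that cone, which then contains a line. So $C(W^\perp)$ is a quotient of $\St\otimes\sgn\det$.

Hence $C(W^\perp)$ is zero, or is irreducible with only scalar endomorphisms. By Jacobson's density theorem, $M(W)\otimes C(W^\perp)$ is zero or irreducible under $\GL(W)\times\GL(V/W)$. The stabilizer of $W$ in $G$ maps onto this group, and $\partial_W$ is equivariant for it. By Lemma \ref{lem:reconstruct}(i) and invariance, $\partial_WN\ne0$. So $\partial_WN$ is the whole target, and $M(V)=N+\ker\partial_W$. Now apply Lemma \ref{lem:reconstruct}(ii).
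\end{proof}

\section{Irreducibility}\label{sec:irreducible}

In this section we multiply the action of $G$ on $M$ by $\sgn\det$, so that $g\langle v\rangle=\langle gv\rangle$. This does not change the invariant subspaces. Fix a basis $e_1,\dots,e_n$ and let $V_k$ be the span of $e_1,\dots,e_k$. Let $B\subset G$ be the group of upper triangular matrices, and put
\[
R_k=\{1+A: A(V)\subseteq V_k,\ A(V_k)=0\}.
\]
The $R_k$ are abelian normal subgroups of $B$. Together they generate the unitriangular group.

\subsection{Triangular simplices}

\begin{definition}
A tuple $w=(w_1,\dots,w_{n+1})$ is \emph{triangular of type $\nu$} if $\nu(i)>i$ and $w_i-w_{\nu(i)}\in V_i$ for $i=1,\dots,n$.
\end{definition}

There are finitely many types. Let $w^\nu$ be the tuple of type $\nu$ with $w_{n+1}=0$ and $w_i-w_{\nu(i)}=e_i$. Any triangular $w$ of type $\nu$ is a translate of $b_ww^\nu$, where $b_w$ is the upper triangular matrix with columns $w_i-w_{\nu(i)}$.

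\begin{lemma}\label{lem:triangular}
Every $\chi_v$ is a signed sum of functions $\chi_w$ with $w$ triangular. On a nonempty Zariski open set of tuples $v$, one can use fixed signs and types, and tuples $w$ that are fixed rational functions of $v$ over $\Q$.
\end{lemma}
\begin{proof}
The case $n=1$ is trivial. For $n\ge2$, write points as $te_1+y$ with $y$ in the span $V'$ of $e_2,\dots,e_n$. For an $n$-tuple $u$ in $V'$ and an affine function $a$ on $V'$, put
\[
\zeta(u,a)=\chi_u(y)\,\bigl(\one[t<a(y)]-\one[t<0]\bigr).
\]
For nondegenerate $v$, the function $\chi_v$ is an alternating sum of terms $\zeta(u,a)$, one for each facet not parallel to $e_1$. Here $u$ is the projection of the facet, and the graph of $a$ contains the facet. By induction we may replace each $u$ by triangular tuples $(u_2,\dots,u_{n+1})$ in $V'$.

Let $a_j$ be the affine function that agrees with $a$ at $u_2,\dots,u_j$ and vanishes at the remaining $u_i$. Then $\zeta(u,a)=\sum_{j=2}^{n+1}\bigl(\zeta(u,a_j)-\zeta(u,a_{j-1})\bigr)$. The $j$th term is $\pm\chi_w$, where
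\[
w_1=u_j,\qquad w_i=u_i+a_j(u_i)e_1\quad(i\ge2).
\]
This tuple is triangular, with $\nu(1)=j$ and the rest of $\nu$ inherited from $u$. All steps are rational in the coordinates, and all signs depend only on indices.
\end{proof}

Fix $1\le k\le n$. For $s\in\K$, let $\delta_s$ multiply $e_1,\dots,e_k$ by $s$ and fix the other basis vectors. The next lemma is a fiberwise form of the polynomial behavior of dilations in the polytope algebra \cite{JT,McM}.

\begin{lemma}\label{lem:shear}
Let $w$ be triangular and nondegenerate.
\begin{enumerate}[(i)]
\item The sequence $m\mapsto\langle\delta_mw\rangle$ is killed by a product of at most $2^n$ operators $T-z$ with $z\in R_k$.
\item If $\varphi$ is an $R_k$-invariant linear map on $M$, then all $(k+1)$-fold finite differences of the function $s\mapsto\varphi\langle\delta_sw\rangle$ on $\K$ vanish.
\end{enumerate}
\end{lemma}
\begin{proof}
The points $w_j$ have exactly $n-k+1$ images in $V/V_k$, and these are affinely independent. Group the indices into classes $J_c$ accordingly, so that $\sum_c(|J_c|-1)=k$. For $j\in J_c$ write $w_j=u_j+\bar w_c$, with $u_j\in V_k$ and $\bar w_c$ in the span of $e_{k+1},\dots,e_n$. For $\mathbf s=(s_c)$, let $D(\mathbf s)\in M$ be the oriented class of the tuple with entries $s_cu_j+\bar w_c$.

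For $j\in J_c$ and $a\in\K$, there is an affine shear that translates the fiber $\bar w_c+V_k$ by $au_j$ and fixes the other fibers $\bar w_{c'}+V_k$ pointwise. Let $z_j^a\in R_k$ be its linear part, and let $T_c^a$ shift the variable $s_c$ by $a$. We claim that for each $c$ and all $a_j\in\K$,
\begin{equation}\label{eqn:shear}
\prod_{j\in J_c}\bigl(1-z_j^{a_j}T_c^{-a_j}\bigr)D=0 .
\end{equation}

Expand the product over subsets $S\subseteq J_c$, and put $\gamma_j=a_j$ for $j\in S$ and $\gamma_j=0$ otherwise. The vertices with indices outside $J_c$ are the same in all terms. Those with indices in $J_c$ lie in the affine space of points $\bar w_c+\sum_{j\in J_c}\beta_ju_j$ with $\sum\beta_j=s_c$. In the coordinates $\beta$, the $j$th vertex is obtained from $\gamma$ by adding $s_c-\sum_i\gamma_i$ to the $j$th entry. If $|J_c|=1$, the two terms coincide and cancel. Otherwise these vertices span the simplex $\{\beta\ge\gamma\}$ or $\{\beta\le\gamma\}$, and its oriented indicator is
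\[
\prod_{j\in J_c}\one[\beta_j>\gamma_j]-\prod_{j\in J_c}\bigl(\one[\beta_j>\gamma_j]-1\bigr).
\]
The alternating sum over $S$ turns each of the two products into $\prod_j(\one[\beta_j>0]-\one[\beta_j>a_j])$, so the total is zero. Taking the join with the fixed vertices preserves this identity, unless it makes all terms degenerate. This proves \eqref{eqn:shear}.

For (i), take all $a_j=1$ and write $z_j=z_j^1$. Then $D$ is killed by the polynomials $\prod_{j\in J_c}(T_c-z_j)$. The quotient of the ring $\Z[R_k][(T_c)_c]$ by these polynomials has a filtration with one step for each choice of indices $j_c\in J_c$, on which each $T_c$ acts as $z_{j_c}$. So $D$ is killed by the product, over all such choices, of $\prod_cT_c-\prod_cz_{j_c}$. There are $\prod_c|J_c|\le2^k$ choices. Now restrict to the diagonal $s_c=m$.

For (ii), equation \eqref{eqn:shear} says that every $|J_c|$-fold difference of $\varphi D$ in the variable $s_c$ vanishes. A difference along the diagonal is a sum of shifted differences in single variables. Among any $k+1$ of the latter, some variable $s_c$ occurs at least $|J_c|$ times.
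\end{proof}

\subsection{An eigenfunctional}

\begin{proposition}\label{prop:nakayama}
Let $\bar M$ be a quotient of $M$ by a $B$-invariant subspace, and let $I$ be the augmentation ideal of $\K[R_k]$. If $I\bar M=\bar M$, then $\bar M=0$.
\end{proposition}
\begin{proof}
Put $r=2^n$. By Lemma \ref{lem:triangular}, the images of nondegenerate triangular simplices span $\bar M$. Let $y$ be one of them. Since $\bar M=I^r\bar M$, we can write
\[
y=\sum_i\prod_{l=1}^r(u_{il}-1)\,y^{(i)},
\]
where $u_{il}\in R_k$ and each $y^{(i)}$ is a scalar multiple of such an image. For $m\geq 1$ put $y_m=\delta_my$ and $y^{(i)}_m=\delta_my^{(i)}$. As $\delta_mu\delta_m^{-1}=u^m$ for $u\in R_k$,
\begin{equation}\label{eqn:vanish}
y_m=\sum_i\prod_{l=1}^r(u_{il}^m-1)\,y^{(i)}_m .
\end{equation}
We shall interpolate in $m$. The right side will vanish to order $r$ at $m=0$, while the left side will satisfy a differential equation of order at most $r$.

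\emph{Step 1: reduction to finite dimension.}
Let $\Lambda\subset R_k$ be generated by the $u_{il}$ and the elements $z$ in the recurrences of Lemma \ref{lem:shear}(i) for these finitely many sequences. By the recurrences, all terms of the sequences lie in a finitely generated module $E$ over the Noetherian ring $\Q[\Lambda]$.

We claim that $E$ embeds, as a $\Q[\Lambda]$-module, in a finite-dimensional complex representation $Z$ of $\Lambda$. By primary decomposition we may assume that $E$ has a single associated prime $\mathfrak p$. Lift a transcendence basis of $\Q[\Lambda]/\mathfrak p$ to elements $t_1,\dots,t_d$ of $\Q[\Lambda]$. Nonzero polynomials in the $t_i$ lie outside $\mathfrak p$, so they act injectively on $E$. Since a power of $\mathfrak p$ kills $E$, inverting them gives a finite-dimensional space over $\Q(t_1,\dots,t_d)$. Embed this field in $\CC$ and extend scalars.

\emph{Step 2: interpolation.}
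The eigenvalues of the elements of $\Lambda$ on $Z$ generate a finitely generated group $\Gamma\subset\CC^*$. Choose $m_0\geq 1$ so that the group $\Gamma^{m_0}$ of $m_0$th powers is free abelian. Choose a subgroup $\mathcal L\subset\CC$ that $\exp$ maps isomorphically onto $\Gamma^{m_0}$. For $z\in\Lambda$, let $A_z$ be the logarithm of $z^{m_0}$ on $Z$ with eigenvalues in $\mathcal L$. It is a polynomial in $z$, so the $A_z$ commute.

Let $\mathcal E$ be the space of finite sums $\sum_{\lambda\in\mathcal L}e^{\lambda t}p_\lambda(t)$, where the $p_\lambda$ are $Z$-valued polynomials. Since $\exp$ is injective on $\mathcal L$, a member of $\mathcal E$ is determined by its values at positive integers. If $\prod_z(T-z)$ kills $(y_m)$, then $\prod_z(T-e^{A_z})$ kills $t\mapsto y_{m_0t}$. So does the scalar polynomial $\prod_z\det(T-e^{A_z})$, whose roots lie in $\Gamma^{m_0}$. Hence this sequence extends to some $Y\in\mathcal E$. Define $Y^{(i)}$ likewise. Then \eqref{eqn:vanish} gives
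\[
Y(t)=\sum_i\prod_{l=1}^r\bigl(e^{tA_{u_{il}}}-1\bigr)Y^{(i)}(t)\qquad\text{for all }t\in\CC ,
\]
so $Y$ vanishes to order at least $r$ at $0$.

On $\mathcal E$ we have $T=e^{\mathsf d}$, where $\mathsf d=d/dt$ is locally finite with eigenvalues in $\mathcal L$. The entire function $(e^\lambda-e^\mu)/(\lambda-\mu)$ has no zero on $\mathcal L\times\mathcal L$. So $T-e^{A_z}$ equals $\mathsf d-A_z$ times an invertible operator, and all these operators commute. Hence $\prod_z(\mathsf d-A_z)Y=0$. This is a monic linear differential equation of order at most $r$, so $Y=0$. Thus $\delta_{m_0}y=0$, and $y=0$.
\end{proof}

\begin{proposition}\label{prop:functional}
Let $N\subsetneq M$ be an invariant subspace. There are an algebraically closed field $\Omega\supseteq\K$, distinct field embeddings $\tau_1,\dots,\tau_q:\K\to\Omega$, and a nonzero $\K$-linear map $\varphi:M\to\Omega$ vanishing on $N$, with the following property. On a nonempty Zariski open set of tuples $v$, the value $\varphi\langle v\rangle$ is a fixed rational function over $\Omega$ of $\tau_1(v),\dots,\tau_q(v)$.
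\end{proposition}
\begin{proof}
Apply Proposition \ref{prop:nakayama} successively for $k=1,\dots,n-1$. This gives a nonzero $B$-quotient of $M/N$ on which unitriangular matrices act trivially. As a module over the group algebra of the diagonal matrices, it is generated by the finitely many $\langle w^\nu\rangle$. So it has a simple quotient, which is the quotient of this commutative algebra by a maximal ideal. Let $\Omega$ be an algebraic closure of that field. We obtain $\varphi\ne0$ with $\varphi(b\alpha)=\psi(b)\varphi(\alpha)$, where $\psi:B\to\Omega^*$ is a character that depends only on the diagonal.

Fix $k$ and put $\theta(s)=\psi(\delta_s)$, with $\theta(0)=0$. Choose $\nu$ with $\varphi\langle w^\nu\rangle\ne0$. Then $\varphi\langle\delta_sw^\nu\rangle=\theta(s)\varphi\langle w^\nu\rangle$ for all $s\in\K$. By Lemma \ref{lem:shear}(ii), all $(k+1)$-fold differences of $\theta$ vanish. By polarization, $\theta=\sum_{d\le k}\theta_d$, where $\theta_d$ is the diagonal of a symmetric $\Q$-multilinear map $\K^d\to\Omega$. Since $\theta(2s)=\theta(2)\theta(s)$, only one degree $d$ occurs, and $d\ge1$.

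So $\theta(s)=\lambda(s^{\otimes d})$ for a $\Q$-linear map $\lambda$ on the ring of symmetric tensors in $\K\otimes_\Q\dots\otimes_\Q\K$. This ring is spanned by the $s^{\otimes d}$ and $\theta$ is multiplicative, so $\lambda$ is a ring homomorphism. The full tensor power is integral over the symmetric tensors, so $\lambda$ extends to it. Restricting the extension to the $d$ factors shows that $\theta$ is a product of $d$ field embeddings.

As $k$ and $s\neq 0$ vary, the $\delta_s$ generate the diagonal matrices. Hence $\psi(b)$ is a Laurent monomial in the $\tau_j(b_{ii})$ for finitely many embeddings $\tau_j$. By Lemma \ref{lem:triangular}, for generic $v$ the value $\varphi\langle v\rangle$ is a fixed sum of terms $\pm\psi(b_w)\varphi\langle w^\nu\rangle$ with $b_w$ rational in $v$. Here we discard the terms in which $b_w$ is identically singular.
\end{proof}

Put $\tau=(\tau_1,\dots,\tau_q)$. The \emph{$\tau$-topology} on $\K^d$ is the pullback of the Zariski topology along $\tau:\K^d\to\Omega^{dq}$. It refines the Zariski topology, and polynomial maps over $\K$ are continuous for it. By Dedekind's lemma the image of $\tau$ spans $\Omega^{dq}$. The image thus contains the $\Q$-span of a basis, so it is Zariski dense. Therefore $\K^d$ is irreducible in the $\tau$-topology.

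\subsection{Singularities detect faces}

\begin{proposition}\label{prop:finite}
Let $G$ act on a set $X$ so that every stabilizer $G_s$ is a proper $\tau$-closed subgroup. Let $(M_s)_{s\in X}$ be subspaces of $M$ such that $M_{gs}=gM_s$, and such that each $\alpha\in M$ lies in all but finitely many $M_s$. If $M_s\ne M$, then there is $0\ne W\subsetneq V$ such that $M_s$ contains the class of every simplex with no $W$-face.
\end{proposition}
\begin{proof}
Let $\Delta=\conv(v_0,\dots,v_n)$ be any simplex with $[\Delta]\notin M_s$. Let $\beta_i$ be its barycentric coordinates, with linear parts $b_i\in V^*$.

\emph{Claim. Every face $F$ of $\Delta$ of positive dimension has a vertex $v_i$ such that $G_s$ contains all invertible maps $1+u\otimes b_i$ with $u\in\lin F$.}

For $p\in V$ in the affine span of $F$ and a vertex $v_i$ of $F$, put $g_{i,p}=1+(p-v_i)\otimes b_i$. Its determinant is $\beta_i(p)$. Up to translation, $g_{i,p}\Delta$ is $\Delta$ with $v_i$ replaced by $p$. Let $O$ be the set of such $p$ with $\beta_i(p)\ne0$ for all vertices $v_i$ of $F$. For $p\in O$, the terms of \eqref{eqn:cocycle} with $v_i\notin F$ vanish. So $[g_{i,p}\Delta]\notin M_s$ for some $v_i\in F$. This means that $g_{i,p}s'=s$ for one of the finitely many $s'$ with $[\Delta]\notin M_{s'}$.

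For fixed $(i,s')$, the condition $g_{i,p}s'=s$ defines a $\tau$-closed subset of $\{p:\beta_i(p)\ne0\}$. As $O$ is irreducible, one of these conditions holds on all of $O$. By density it holds whenever $\beta_i(p)\ne0$. Taking $p=v_i$ gives $s'=s$, and the claim follows.

Now let
\[
U=\{b\in V^*: G_s\text{ contains all invertible maps }1+u\otimes b,\ u\in V\}.
\]
This set does not depend on $\Delta$, and conjugation shows that $G_s$ preserves it. It is closed under scalars. It is also closed under sums, because $G_s$ is $\tau$-closed and for generic $u$,
\[
1+u\otimes(b+b')=(1+u\otimes b)\Bigl(1+\frac{u}{1+b(u)}\otimes b'\Bigr).
\]
The claim for $F=\Delta$ gives $U\ne0$. The invertible maps $1+u\otimes b$ generate $G$, so $U\ne V^*$. Let $W\subset V$ be the annihilator of $U$. It is a proper nonzero subspace preserved by $G_s$.

Let $F$ be the face of $\Delta$ spanned by the $v_i$ with $b_i|_W\ne0$. Then $W\subseteq\lin F$, so $\dim F>0$. Take the vertex $v_i$ of $F$ given by the claim, and choose $w\in W$ with $b_i(w)=1$. For generic $u\in\lin F$ we get $w+u=(1+u\otimes b_i)w\in W$. So $\lin F=W$. Thus every simplex whose class lies outside $M_s$ has a $W$-face.
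\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:irreducible}(i)]
We use induction on $n$. For $n=1$ the space $M$ has dimension one. For $n\ge2$ it is nonzero, since a suitable $\partial_H$ sends a simplex to one of its facets. Suppose that $0\ne N\subsetneq M$ is invariant, and take $\varphi$ and $\tau$ from Proposition \ref{prop:functional}. The group $\tau(G)$ is Zariski dense in $\bG=\GL_n(\Omega)^q$.

For $\alpha\in M$ define $\Phi_\alpha:G\to\Omega$ by $\Phi_\alpha(g)=\varphi(g\alpha)$. Then $\Phi_\alpha=0$ for $\alpha\in N$. Let $\alpha_0=\langle0,e_1,\dots,e_n\rangle$. Since $\alpha_0$ generates $M$, the function $\Phi_{\alpha_0}$ is nonzero, and every $\Phi_\alpha$ is a combination of its right translates. By Proposition \ref{prop:functional} and translation invariance, each $\Phi_\alpha$ therefore agrees on a nonempty $\tau$-open set with $\Psi_\alpha\circ\tau$, for a unique rational function $\Psi_\alpha$ on $\bG$.

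\emph{Case 1: $\Psi_{\alpha_0}$ is zero, or has a pole on $\bG$.} If it is zero, let $Z_\alpha\subset\bG$ be the Zariski closure of $\{\tau(g):\Phi_\alpha(g)\ne0\}$. If it has a pole, let $Z_\alpha$ be the union of the polar divisors of $\Psi_\alpha$. In both situations $Z_{\alpha_0}$ is nonempty, of some dimension $d<\dim\bG$, and
\[
Z_{\alpha+c\alpha'}\subseteq Z_\alpha\cup Z_{\alpha'},\qquad Z_{g\alpha}=Z_\alpha\,\tau(g)^{-1},\qquad Z_\alpha=\emptyset\ \text{ for }\alpha\in N .
\]
It follows that $\dim Z_\alpha\le d$ for all $\alpha$.

Let $X$ be the set of irreducible closed subsets of $\bG$ of dimension $d$, with $g$ acting by $Y\mapsto Y\tau(g)^{-1}$. The stabilizer of $Y$ in $\bG$ is closed and proper. So its stabilizer in $G$ is $\tau$-closed and, by density, proper. Put $M_Y=\{\alpha:Y\not\subseteq Z_\alpha\}$. This is a subspace because $Y$ is irreducible, and it contains $N$. Each $Z_\alpha$ has finitely many components of dimension $d$, so Proposition \ref{prop:finite} applies. Let $Y$ be such a component of $Z_{\alpha_0}$. Then the proper subspace $M_Y$ contains $N$ and all simplices with no $W$-face, for some $0\ne W\subsetneq V$. This contradicts Proposition \ref{prop:dense}.

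\emph{Case 2: $\Psi_{\alpha_0}$ is nonzero and has no pole on $\bG$.} Then it is a polynomial divided by powers of the $q$ determinants. Define a rational function of $n+1$ points of $\Omega^{nq}$ by
\[
\Psi(v_0,\dots,v_n)=\Psi_{\alpha_0}(v_1-v_0,\dots,v_n-v_0).
\]
By density, $\Psi$ inherits three properties from $\varphi\langle v\rangle$. It is alternating, it satisfies \eqref{eqn:cocycle}, and $\Psi(2v)=2\Psi(v)$. The denominator on the left of \eqref{eqn:cocycle} is a product of irreducible determinants that do not involve $p$. The denominators on the right are products of irreducible determinants that do involve $p$. So $\Psi$ is a polynomial. Being homogeneous of degree one, it equals $\sum_i\ell_i(v_i)$ for linear forms $\ell_i$. Since $n\ge2$, we can swap two points other than $v_i$, which gives $\ell_i=-\ell_i$. So $\Psi=0$, a contradiction.
\end{proof}

\section{Invariant subspaces and factorization}\label{sec:main}

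\begin{proof}[Proof of Theorem \ref{thm:irreducible}(ii)]
The listed spaces are invariant. Since $-1\in G$, an invariant subspace is the sum of its even and odd parts. So let $N\ne0$ be invariant and consist of functions of one parity, and let $f\in N$ have maximal order $k$. By Lemma \ref{lem:order}(ii), $N\subseteq L_k$. We show by induction that $L_j\subseteq N$ for $0\le j\le k$ with $j\equiv k\pmod 2$. By Lemma \ref{lem:limits}(ii), we may apply singular maps to $f$.

Suppose $j\le1$. Choose $\xi\in V^*$ with $f(\xi)\ne0$. For every $e\in V$, the space $N$ contains $x\mapsto f((e\cdot x)\xi)$. This function is $f(\xi)\,e\cdot x$ if $j=0$, and $f(\xi)\,|e\cdot x|$ if $j=1$. Such functions span $L_j$.

Suppose $j\ge2$. By Lemma \ref{lem:order}(i), there are a subspace $H$ of dimension $j-1$ and a nonzero $\xi\in H^\perp\cap V^*$ with $[f_\xi]\ne0$ in $M(H)$. By parity, $f_{-\xi}(x)=(-1)^{j-1}f_\xi(-x)$. So Lemma \ref{lem:order}(ii) gives $[f_{-\xi}]=-[f_\xi]$. Choose $e\in V$ with $\xi(e)=1$ and a projection $\pi_H$ onto $H$. The map $\pi=\pi_H+e\otimes\xi$ has image $W=H\oplus\K e$, fixes $H$ pointwise, and satisfies $\xi\circ\pi=\xi$. Hence the class of $\pi f$ in $M(W)$ satisfies
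\[
\partial_H[\pi f]=[f_\xi]-[f_{-\xi}]=2[f_\xi]\ne0 .
\]
By Theorem \ref{thm:irreducible}(i), $N\cap\cP(W)$ maps onto $M(W)$. By invariance this holds for all $W$ of dimension $j$. So every element of $L_j$ is congruent modulo $N$ to an element of $L_j\cap\cP_{j-1}=L_{j-2}$, which lies in $N$ by induction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:minkowski}]
Positive coefficients can be absorbed into the affine maps. So the maps exist if and only if $h_Q$ lies in the span $N$ of the $h_{AP}$, with $A$ invertible and affine. This is the smallest invariant subspace containing $h_P$ and $\cP_0$. By Theorem \ref{thm:irreducible}(ii), $N=L_a\oplus L_b$ with $a=\ord(h_P+h_{-P})$ and $b=\ord^-P$. Splitting $h_Q$ into its even and odd parts gives the criterion. Finally, $N=\cP(V)$ if and only if $\{a,b\}=\{n-1,n\}$. As $a$ and $b$ have different parities, this says that both are at least $n-1$.
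\end{proof}

\begin{corollary}\label{cor:faces}
Let $\mathcal F\subseteq\cP(V)$ be closed under all maps $f\mapsto f_\xi$, and let $k\ge0$ be the maximal order of its members. Then $G\mathcal F$ spans $\cP_k(V)$.
\end{corollary}
\begin{proof}
If $k\ge2$, then $\mathcal F$ contains a function of order $k-1$ by Lemma \ref{lem:order}(i). The same holds for $k=1$, since a nonzero function has a nonzero linear piece. In all cases, Theorem \ref{thm:irreducible}(ii) shows that the span is $L_k\oplus L_{k-1}=\cP_k(V)$.
\end{proof}

For $k\ge0$, let $\cH_k$ be the span of the real constants and the translates of members of $\cP_k(V)$. The next lemma is a version of the arity criterion of Koutschan, Ponomarchuk and Schicho \cite{KPS}.

\begin{lemma}\label{lem:local}
A PL function $f$ lies in $\cH_k$ if and only if $\ord f\le k$.
\end{lemma}
\begin{proof}
Necessity is clear. Suppose $\ord f\le k$. By Lemma \ref{lem:units}, $f\in\cH_n$. If $f\in\cH_j$ with $j>k$, write $f=\sum_if_i(x-a_i)+f'$. Here $f'\in\cH_{j-1}$, $f_i\in\cP(W_i)$, $\dim W_i=j$, and the affine spaces $a_i+W_i^\perp$ are distinct. A generic point $x$ of the $i$th space lies on none of the others, so $f_x\equiv f_i$ modulo $\cP_{j-1}$. Hence $f_i\in\cP_{j-1}$ for all $i$, and $f\in\cH_{j-1}$.
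\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:network}]
Regard $\cP(\K^m)$ and $\cP(\K^n)$ as subspaces of $\cP(V)$, where $V=\K^{\max(m,n)}$.

(i) If $f=\sum c_i\sigma(A_ix+b_i)$, then $f_\infty=\sum c_i\sigma_\infty(A_ix)$. So the even and odd parts of $f_\infty$ have orders at most those of $\sigma_\infty$. By Lemma \ref{lem:order}(ii), $\cP(\K^n)$ contains functions of each parity with order at least $n-1$. This proves necessity.

Conversely, suppose that both orders are at least $n-1$. By Theorem \ref{thm:irreducible}(ii), the functions $\sigma_\infty(Ax)$ span $\cP(\K^n)$. Real constants are differences of translates of linear functions. So by Lemma \ref{lem:units}, the functions $\sigma_\infty(Ax+b)$ span all PL functions. They lie in $\cN_n(\sigma)$ by Lemma \ref{lem:limits}(i).

(ii) If $f=\sum c_i\sigma(A_ix+b_i)$ near a point $x$, then $f_x=\sum c_i\,\sigma_{A_ix+b_i}\circ A_i$. This proves necessity. Conversely, let $k=\ord\sigma\geq0$. On a bounded set,
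\[
\sigma_y(Ax+b)=\varepsilon^{-1}\bigl(\sigma(y+\varepsilon(Ax+b))-\sigma(y)\bigr)
\]
for small rational $\varepsilon>0$, and the right side lies in $\cN_n(\sigma)$. By Corollary \ref{cor:faces} for $\mathcal F=\{\sigma_y:y\in\R^m\}$, the functions on the left span $\cH_k$. Now apply Lemma \ref{lem:local}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:tropical}]
Take $\K=\Q$.

(i) We have $g_\infty=h_{\Newt(g)}$, so necessity follows from Theorem \ref{thm:network}(i). If $\Newt(g)$ is universal, the proof of that theorem writes any polynomial $f$ as a rational combination of functions $g_\infty(Ax+b)$ with $A$ rational. For a positive integer $d$, such a function equals $d^{-1}g_\infty(dAx+db)$. If $d$ is sufficiently divisible, Lemma \ref{lem:limits}(i) turns it into a rational combination of functions $g(A'x+b')$ with $A'$ integral. Clearing denominators gives the factorization of a power of $f$.

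(ii) Let $k=\max_{P\in\cS}\ord P$. The functions $f_x$ are the support functions of the cells of $\Delta_f$. By Lemma \ref{lem:local}, the condition on cells says that $f\in\cH_k$. The $\cS$-units are the functions $c+h_P(x-a)$ with $P$ a lattice translate of a member of $\cS$. Apply Corollary \ref{cor:faces} to the support functions of these translates. Every rational matrix is a positive multiple of an integer one, so the $\cS$-units span $\cH_k$ over $\Q$. Thus $f\in\cH_k$ if and only if a positive integer multiple of $f$ is an integer combination of $\cS$-units.
\end{proof}

\section{Two families of factors}\label{sec:families}

\begin{proposition}[Pyramids]\label{prop:pyramid}
Let $P\subset\R^n$ have dimension $n\ge2$. If a facet $F$ of $P$ has order $n-1$ and is parallel to no other facet, then $P$ is universal. In particular, every $n$-dimensional pyramid is universal and has order $n$.
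\end{proposition}
\begin{proof}
Let $\xi$ be the outer normal of $F$. Then $\dim P^{-\xi}\le n-2$, so $(h_P\pm h_{-P})_\xi\equiv h_F$ modulo $\cP_{n-2}$. Hence $P$ is universal, and by parity $\ord P=n$. In a pyramid, a facet through the apex is again a pyramid. It meets every other facet, so it is parallel to none. Segments have order one, and induction finishes the proof.
\end{proof}

\begin{example}
Let $g'$ be any tropical polynomial in $x_2,\dots,x_n$ whose Newton polytope has dimension $n-1$. Then the substitutions of $\max(0,x_1+g')$ factorize a power of every tropical polynomial in $n$ variables. The choice $g'=\sum_i|x_i|$ gives the two-layer theorem of \cite{BHRSY}. For this choice and $n\ge4$ the power cannot be dropped, by the depth lower bound for networks with integer weights \cite{HHL}.
\end{example}

\begin{proposition}[Symmetric polytopes]
Let $P\subset\R^n$ be a centrally symmetric $n$-polytope, $n\ge2$, one of whose facets is a pyramid. A polytope is a signed Minkowski sum of affine images of $P$ if and only if it is centrally symmetric. Moreover, every polyhedral norm on $\R^n$ is a finite signed sum of norms $\|Ax\|_\infty$ with $A\in\GL_n(\R)$.
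\end{proposition}
\begin{proof}
A polytope $Q$ is centrally symmetric exactly when $\ord^-Q=0$. The facet gives $\ord^+P\ge n-1$, so $\ord^+P$ is the largest odd number not exceeding $n$. Apply Theorem \ref{thm:minkowski}. If $P$ is the cross-polytope and $\K=\R$, then $h_P=\|\cdot\|_\infty$ generates all even functions in $\cP(\R^n)$, by Theorem \ref{thm:irreducible}(ii).
\end{proof}

\section{Algorithms and examples}\label{sec:algorithm}

The conditions in our theorems are finite tests. Consider a flag $W_1\subset\dots\subset W_k=W$ with $\dim W_i=i$, and let $\xi_i$ be a linear form on $W_{i+1}$ with kernel $W_i$. For a polytope $F$ with $\lin F\subseteq W$, the element $\partial_{W_1}\cdots\partial_{W_{k-1}}[F]$ of $M(W_1)$ is the Hadwiger invariant
\begin{equation}\label{eqn:hadwiger}
\sum_{\epsilon\in\{\pm1\}^{k-1}}\epsilon_1\cdots\epsilon_{k-1}\;
\mathrm{length}\Bigl(\bigl(\cdots(F^{\epsilon_{k-1}\xi_{k-1}})\cdots\bigr)^{\epsilon_1\xi_1}\Bigr).
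\end{equation}
By Lemma \ref{lem:reconstruct}(i), a class in $M(W)$ vanishes if and only if all its Hadwiger invariants vanish. Only flags parallel to chains of faces can contribute. Together with Lemma \ref{lem:order}, this shows that orders do not change when $\K$ is enlarged, and it justifies the following procedures.

\begin{enumerate}
\item \emph{Order of $P$.} Return the largest $k\geq 1$ such that some $k$-face of $P$ has a nonzero invariant \eqref{eqn:hadwiger}. Return $0$ if $P$ is a point.
\item \emph{Universality of an $n$-polytope $P$.} For each of the two signs, search for a facet normal $\xi$ with $[P^\xi]\pm[P^{-\xi}]\ne0$ in $M(\ker\xi)$. Accept if both searches succeed.
\item \emph{Membership of a power of $f$ in $\Z[\cS]$.} For $\cS$ as in Theorem \ref{thm:tropical}(ii), apply (1) to each cell of $\Delta_f$ and compare with the maximal order in $\cS$.
\end{enumerate}

For fixed $n$ and rational input there are polynomially many chains of faces, so each procedure runs in polynomial time.

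\begin{example}
Call two $3$-polytopes equivalent if each is a signed Minkowski sum of affine images of the other, with $\K=\R$. There are exactly four classes, given by the values of $(\ord^+,\ord^-)$:
\[
\text{cube }(1,0),\quad\text{triangular prism }(1,2),\quad\text{octahedron }(3,0),\quad\text{tetrahedron }(3,2).
\]
The regular dodecahedron is centrally symmetric. Its facets have no parallel edges, so they have order two. Hence the dodecahedron is equivalent to the octahedron.
\end{example}

\section{Summary and open questions}\label{sec:summary}

We classified the linearly invariant spaces of virtual polytopes. This determines which polytopes can be built from a given one, which tropical polynomials are universal factors, and what one layer of any piecewise linear activation computes on bounded sets. The criteria are effective, but our proof gives no bound on the size of a factorization.

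\begin{open}
For a given universal polytope $P$, how many affine images of $P$ are needed to express a simplex?
\end{open}

\begin{open}
What is the least power needed in Theorem \ref{thm:tropical}, and which primes divide it?
\end{open}

The space $M(V)$ corresponds to weight one in the algebra of polytopes modulo translations and dissections \cite{JT}. Lemmas \ref{lem:triangular} and \ref{lem:shear} do not depend on the weight.

\begin{open}
Are the components of higher weight also irreducible under $\GL(V)$?
\end{open}

\end{document}
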